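\documentclass{amsart}
\usepackage{amssymb,enumitem}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{question}[theorem]{Question}
\newcommand{\C}{\mathbb C}
\newcommand{\cO}{\mathcal O}
\newcommand{\ddb}{\sqrt{-1}\partial\overline\partial}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title[Finite generation on complete Hermitian manifolds]{Finite generation and uniformization for complete Hermitian manifolds with nonnegative bisectional curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $M^n$ be a complete Hermitian manifold with nonnegative Chern bisectional curvature which carries $n$ algebraically independent holomorphic functions of polynomial growth. We prove that $M$ is an affine algebraic variety whose regular functions are exactly the holomorphic functions of polynomial growth. In particular, these functions form a finitely generated ring. Nothing is assumed on the torsion or on the volume growth. As a consequence, Yau's finite generation conjecture holds for every complete Hermitian surface with nonnegative bisectional curvature.

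If the distance function also satisfies a ball-box inequality, we show that $M$ is biholomorphic to $\C^n$, and we determine all the spaces of holomorphic functions of polynomial growth.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Statement of the main results}

Yau \cite{Yau} posed three problems on complete noncompact K\"ahler manifolds with nonnegative bisectional curvature: to bound the dimension of the spaces of holomorphic functions of polynomial growth, to prove that these functions form a finitely generated ring, and to identify the manifold with $\C^n$ when the curvature is positive. The sharp dimension bound is due to Ni \cite{Ni} and Chen--Fu--Yin--Zhu \cite{CFYZ}. Mok \cite{Mok} obtained an affine embedding under assumptions on volume growth and curvature decay. Liu \cite{Liu2} proved finite generation. His main step is that $M$ is affine when its volume growth is maximal, and the general case is reduced to this one by a splitting theorem. Uniformization was proved under maximal volume growth in \cite{Liu3,LT}, and under positive curvature in the recent preprint \cite{OAI}.

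Yu--Zhang \cite{YZ} raised the problem of extending Liu's theorems to Hermitian manifolds. As a first step they extended his three circle theorem \cite{Liu1}, under a curvature condition which contains a torsion term and fails on the complex Heisenberg group. Miao--Wu--Yang \cite{MWY} proved gradient estimates and Liouville theorems under a growth condition on the torsion, and described the functions of polynomial growth on complex Lie groups. Li--Wu--Yang \cite{LWY} removed the torsion condition when the Chern curvature vanishes. To our knowledge, finite generation has not been proved for any general class of Hermitian metrics which are neither K\"ahler nor Chern-flat.

Let $(M^n,g)$ be a connected complete Hermitian manifold. We write $BI\ge0$ if its Chern curvature satisfies $R(U,\overline U,V,\overline V)\ge 0$ for all $(1,0)$-vectors $U,V$. Fix $p\in M$ and set
\[
r=3+d(\cdot,p),\qquad \cO_d(M)=\{f\in\cO(M):\ \sup r^{-d}|f|<\infty\},\qquad \cO_P(M)=\bigcup_d\cO_d(M).
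\]
Following \cite{LWY}, we say that $M$ has \emph{Property (H)} if $n$ elements of $\cO_P(M)$ are local coordinates at some point. When $BI\ge0$, this is equivalent to $\cO_P(M)$ having transcendence degree $n$; see Lemma \ref{field}. It takes the place of maximal volume growth.

\begin{theorem}\label{main}
Let $(M^n,g)$ be a complete Hermitian manifold with $BI\ge0$ and Property (H). Then $\cO_P(M)$ is finitely generated, and the evaluation map
\[
M\longrightarrow\Spec\cO_P(M)
\]
is a biholomorphism onto a smooth affine variety. Moreover, $\pi_1(M)$ is finite, and every point of $M$ lies on a nonconstant algebraic curve $\C\to M$.
\end{theorem}

\begin{corollary}\label{surface}
On every complete Hermitian surface with $BI\geq0$, the ring $\cO_P(M)$ is finitely generated.
\end{corollary}

The torsion in Theorem \ref{main} can grow faster than any prescribed function of $r$; see Example \ref{wild}. Even the Stein property is part of the conclusion. In the K\"ahler case we obtain a proof of Liu's affine embedding theorem, under Property (H), which uses neither Gromov--Hausdorff limits nor the heat equation.

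Our second theorem identifies the variety when the distance is comparable to a weighted norm of holomorphic functions.

\begin{theorem}\label{unif}
Let $(M^n,g)$ be as in Theorem \ref{main}. Assume that there are $h_1,\dots,h_N\in\cO(M)$ and positive numbers $e_1,\dots,e_N,C$ such that
\begin{equation}\label{ballbox}
C^{-1}r\le 1+\sum_i|h_i|^{1/e_i}\le Cr.
\end{equation}
Then there are a biholomorphism $(z_1,\dots,z_n):M\to\C^n$ and real numbers $w_j\ge1$ such that $r\asymp1+\sum_j|z_j|^{1/w_j}$. For every $d\ge0$,
\[
\cO_d(M)=\operatorname{span}\bigl\{z_1^{\alpha_1}\cdots z_n^{\alpha_n}\ \big|\ \alpha_1w_1+\dots+\alpha_nw_n\le d\bigr\}.
\]
\end{theorem}

On a simply connected nilpotent complex Lie group, \eqref{ballbox} is the ball-box inequality of Guivarc'h \cite{Gui}, and the formula for $\cO_d$ was proved in \cite{MWY}. Theorem \ref{unif} shows that this formula needs neither a group structure nor flatness.

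The usual tools are not available here. The Laplacian comparison theorem \cite{CY} requires a bound on the torsion. There is no complete K\"ahler metric with which to start the $L^2$ theory. The blow-downs of $M$ may be sub-Riemannian. We use instead that the dual norm is plurisubharmonic (PSH) on $T^*M$. The proof of Theorem \ref{main} has three steps.
\begin{enumerate}[label=(\arabic*)]
\item The maximum of a PSH function over geodesic balls is PSH in the center and the logarithm of the radius. Together with a quantitative inverse function theorem, this turns $\log r$ into a strictly PSH exhaustion.
\item $L^2$ extension shows that $M$ is covered by affine open sets.
\item Holomorphic discs can be moved with control on their boundaries. This gives a {\L}ojasiewicz inequality, and then a proper map of polynomial growth.
\end{enumerate}
For Theorem \ref{unif} we transport affine lines of minimal growth along paths. This produces a free action of $\C$, and we induct on the dimension.

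Several of these ideas have antecedents. Step (1) is related to Takeuchi's theorem \cite{Tak}, to Demailly's regularization \cite{Dem94}, and to the three circle theorems of \cite{Liu1,YZ}. The passage from $L^2$ estimates to algebraic structures goes back to \cite{Mok,Dem85}. Lemma \ref{linear}(1) is a classical fact of interpolation theory \cite{CS}. Holomorphic discs in $T^*M$ are used in \cite{OAI}, for a different purpose. Section \ref{Sec5} is modeled on Mori's bend and break \cite{Mori} and its logarithmic version \cite{CZ}, and the inductive splitting of a factor $\C$ appears for Chern-flat metrics in \cite{LWY}.

\subsection{Further discussion}

Two parts of the Hermitian problem are not settled here. Inequality \eqref{ballbox} does not follow from Property (H); see Example \ref{conf}. It is not needed for the conclusion $M\cong\C^n$ in the Chern-flat case \cite{LWY}, nor in the K\"ahler case with maximal volume growth \cite{Liu3}.

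\begin{question}
Is every manifold in Theorem \ref{main} biholomorphic to $\C^n$?
\end{question}

We prove finite generation when the transcendence degree of $\cO_P(M)$ is $0$, $1$ or $n$. The K\"ahler reduction of the other cases uses an isometric splitting, which has no Hermitian analogue \cite{MWY}.

\begin{question}
Is $\cO_P(M)$ finitely generated whenever $g$ is complete and $BI\ge0$?
\end{question}

Section \ref{Sec2} treats PSH functions on geodesic balls, and Section \ref{Sec3} constructs the exhaustion. Theorem \ref{main} and Corollary \ref{surface} are proved in Section \ref{Sec4}, and Theorem \ref{unif} in Section \ref{Sec5}. Section \ref{Sec6} contains examples.

\section{Preliminaries on plurisubharmonic functions}\label{Sec2}

\subsection{Conventions}

From now on $(M^n,g)$ is connected, complete and noncompact, with $BI\ge0$. We write $A=\cO_P(M)$, and $K$ for its field of fractions. We identify real tangent vectors with $(1,0)$-vectors in such a way that lengths agree. Thus $|df|$ is the local Lipschitz constant of a holomorphic function $f$. The constants $c,C,N$ may change from line to line. Our PSH functions are continuous maps to $[-\infty,\infty)$ which are not identically $-\infty$. We say that $u$ has \emph{logarithmic growth} if $u\le C\log r$.

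A continuous Hermitian metric is called \emph{semipositive} if $\log|\xi|$ is PSH on the holomorphic cotangent bundle $T^*M$. For a smooth metric, this is equivalent to $BI\ge0$, and also to $|\xi|^2$ being PSH. In that case $\log|\alpha|$ is PSH for every nonzero tuple $\alpha$ of holomorphic $k$-forms, and $K_M^{-1}$ has semipositive curvature. We refer to \cite{Dem} for these facts, and for the theorems of Richberg, Grauert and H\"ormander used below.

\subsection{Maxima over geodesic balls}

For a PSH function $u$ and $t>0$, put
\[
u_t(x)=\max_{\overline B(x,t)}u .
\]
This is a finite continuous function of $(x,t)$.

\begin{proposition}\label{sup}
The function $(x,\tau)\mapsto u_{\exp(\re\tau)}(x)$ is PSH on $M\times\C$. If $u$ is strictly PSH on $\{u>-\infty\}$, then each $u_t$ is strictly PSH on $M$.
\end{proposition}

\begin{proof}
Fix $x$, $t=e^{\re\tau}$, $v\in T_xM$ and $a\in\C$. By the maximum principle, $u_t(x)=u(y)$ for some $y$ with $d(x,y)=t$. Let $\gamma:[0,1]\to M$ be a minimizing geodesic from $x$ to $y$. Let $D$ be the Chern connection and $\Tor$ its torsion. Solve the linear equations
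\begin{equation}\label{transport}
\begin{aligned}
D_sW_1+\Tor(W_1,\dot\gamma)&=a\dot\gamma,& W_1(0)&=v,\\
D_sW_2+\Tor(W_2,\dot\gamma)&=\dot\gamma,& W_2(0)&=0 .
\end{aligned}
\end{equation}
There is a smooth family of paths $\gamma_{\lambda,\mu}(s)$, holomorphic in $(\lambda,\mu)$ near $0$, with variation fields $W_1,W_2$. Indeed, we take $\gamma+\lambda W_1+\mu W_2$ in charts, and patch by convex combinations whose coefficients depend only on $s$.

For fixed $s$, the velocity $\sigma=\partial_s\gamma_{\lambda,\mu}(s)$ is a holomorphic section of the pullback of $TM$. At the origin, \eqref{transport} says that $D_\lambda\sigma=a\sigma$ and $D_\mu\sigma=\sigma$. Hence
\[
\partial_\lambda|\sigma|^2=a|\sigma|^2,\qquad \partial_\mu|\sigma|^2=|\sigma|^2,\qquad
\partial_\lambda\partial_{\bar\lambda}|\sigma|^2=|a|^2|\sigma|^2-R(W_1,\overline W_1,\sigma,\overline\sigma).
\]
The energy $E=\int_0^1|\sigma|^2ds$ therefore satisfies, at the origin,
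\[
\partial_\lambda\log E=a,\qquad \partial_\mu\log E=1,\qquad \partial_\lambda\partial_{\bar\lambda}\log E\le0 .
\]
Put $\mu=b\lambda^2$, with $b$ chosen to cancel the harmonic quadratic term of $\log E$. The resulting paths have length at most
\[
t_\lambda=t\exp\bigl(\re(a\lambda)+C|\lambda|^3\bigr).
\]
Their endpoints $x_\lambda,y_\lambda$ are holomorphic in $\lambda$, with derivatives $v$ and $W_1(1)$ at $0$. Thus
\begin{equation}\label{support}
u_{t_\lambda}(x_\lambda)\ge u(y_\lambda),\qquad\text{with equality at }\lambda=0 .
\end{equation}
We average over small circles. It follows that a $C^2$ function which touches $u_{\exp(\re\tau)}(x)$ from above at $(x,\tau)$ has nonnegative Levi form in the direction $(v,a)$. This property characterizes continuous PSH functions.

In particular, $u_t(x)$ is convex in $\log t$, so it is locally Lipschitz in $t$, locally uniformly in $x$. For $a=0$, \eqref{support} then gives $u_t(x_\lambda)\ge u(y_\lambda)-C|\lambda|^3$. When $x$ stays in a compact set, $y$ stays in a compact subset of $\{u>-\infty\}$, and $|W_1(1)|\ge c|v|$ by Gr\"onwall's inequality. So the Levi forms of the test functions have a locally uniform positive lower bound. This proves the second assertion.
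\end{proof}

\subsection{Functions of polynomial growth}

Let $u$ be PSH with logarithmic growth. By convexity, $\deg u=\lim_{t\to\infty}u_t(x)/\log t$ exists. It does not depend on $x$, and
\begin{equation}\label{three}
u_s(x)\ge u_t(x)-\deg u\cdot\log(t/s),\qquad 0<s\le t.
\end{equation}
Take $s=1$ and $t=2r(x)$, and use $u_{2r(x)}(x)\ge u_{r(x)}(p)$. We get
\begin{equation}\label{small}
u_1(x)\ge-o(\log r(x))\qquad\text{as }x\to\infty .
\end{equation}
For $0\ne f\in A$ we write $\deg f=\deg\log|f|$. Convexity also shows that the vanishing order of $f$ at any point is at most $\deg f$, and that $|df|(x)\le t^{-1}\max_{\overline B(x,t)}|f-f(x)|$. In particular, $f$ is constant if $\deg f<1$, and
\begin{equation}\label{grad}
|df|\le Cr^{d-1}\qquad\text{for }f\in\cO_d(M).
\end{equation}

\begin{lemma}\label{field}
Let $f_1,\dots,f_k\in A$ satisfy $df_1\wedge\dots\wedge df_k\not\equiv0$, with $k$ maximal. Then $\dim\cO_d(M)\le\binom{k+\lfloor d\rfloor}{k}$, and $K$ is a finite extension of $\C(f_1,\dots,f_k)$.
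\end{lemma}

\begin{proof}
This is the Poincar\'e--Siegel argument, as in \cite{Mok,Ni}. Near a general point, every element of $A$ is a function of $f_1,\dots,f_k$. The bound on vanishing orders gives the first assertion. Let $f_i\in\cO_e$, and let $s$ elements of $\cO_{e'}$ be linearly independent over $\C(f_1,\dots,f_k)$. Then $\dim\cO_{je+e'}\ge s\binom{k+j}{k}$ for all $j$. Letting $j\to\infty$, we get $s\le e^k$.
\end{proof}

\section{A plurisubharmonic exhaustion}\label{Sec3}

For a holomorphic map $F=(f_1,\dots,f_n):M\to\C^n$, we write
\[
J=df_1\wedge\dots\wedge df_n,\qquad |dF|^2=\sum|df_i|^2,\qquad M^0=\{J\neq0\}.
\]

\subsection{A quantitative inverse function theorem}

\begin{lemma}\label{chart}
Suppose that $|dF|\le1$ on $B(x,1)$ and $J(x)\ne0$. Then $F$ has a holomorphic inverse on the Euclidean ball with center $F(x)$ and radius $|J(x)|^2/64$. This inverse sends $F(x)$ to $x$ and takes values in $B(x,1)$.
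\end{lemma}

\begin{proof}
Assume $F(x)=0$. The map $F$ is locally biholomorphic on $M^0$. It suffices to lift to $M^0\cap B(x,1)$ the disc of the stated radius in each complex line through $0$, because lifts of radial segments depend continuously on the segment. After a unitary change of coordinates, the line is the first axis.

Let $\beta=df_2\wedge\dots\wedge df_n$. Let $\Sigma$ be the component through $x$ of the smooth curve $\{f_2=\dots=f_n=0,\ \beta\ne0\}$. We give $\Sigma$ the metric $h=|\beta|^{-2}g|_\Sigma$. Then $|df_1|_h=|J|$, so $h=|J|^{-2}|df_1|^2$ away from the isolated zeros of $J|_\Sigma$. Since $\log|J|$ is PSH, $h$ has Gauss curvature $\kappa\ge0$.

On $B(x,1)$ we have $h\geq g|_\Sigma$. There $\log|\beta|$ is Lipschitz for $h$, because $|\beta|$ is Lipschitz for $g$. Hence the $h$-ball $\Omega$ with center $x$ and radius $1/2$ is relatively compact in $\Sigma$ and lies in $B(x,1)$. The function $f_1$ is nonconstant on $\Omega$, and $|f_1|<1$. So $\Omega$ is covered by the unit disc $\Delta$, say by $\phi:\Delta\to\Omega$ with $\phi(0)=x$.

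We now use the argument of the Ahlfors--Schwarz lemma. Write the Poincar\'e metric of $\Omega$ as $e^{2v}h$. Then $\Delta_hv=e^{2v}+\kappa\ge e^{2v}$. Let $s$ be the $h$-distance from $x$, and put $b=\log\frac{2a}{a^2-s^2}$ with $a=1/4$. Since $\kappa\ge0$, we have $\Delta_hb\le e^{2b}$ on $\{s<a\}$ in the barrier sense. The maximum principle gives $v\le b$. Hence $|\phi'(0)|_h\ge1/4$.

Thus $f_1\circ\phi:\Delta\to\Delta$ fixes $0$, and its derivative there has modulus at least $|J(x)|/4$. By Landau's theorem it has an inverse branch on the disc of radius $|J(x)|^2/64$. Composing with $\phi$ gives the lift. Along the lift $df_1|_\Sigma\ne0$, so $J\neq0$.
\end{proof}

\subsection{Construction of the exhaustion}

Assume Property (H), and let $F\in A^n$ satisfy $J\not\equiv0$. Put
\[
L(x)=\max_{\overline B(x,1)}\bigl(2+|F|+|dF|\bigr).
\]
By Proposition \ref{sup} and \eqref{grad}, $\log L$ is PSH with logarithmic growth. For $x\in M^0$, let $\delta(x)$ be the supremum of all $t\le1$ with the following property: $F$ has an inverse on the ball of radius $t$ about $F(x)$, which sends $F(x)$ to $x$ and whose image has diameter at most $2$. Lemma \ref{chart}, applied to $F/L(x)$, gives
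\begin{equation}\label{radius}
\delta\ge cL^{-2n}|J|^2 .
\end{equation}

\begin{proposition}\label{exh}
There is a smooth strictly PSH function $\Phi$ on $M$ with $\frac12\log r\le\Phi\le C\log r$. In particular, $M$ is Stein.
\end{proposition}

\begin{proof}
Give $M^0$ the flat metric $\omega=\ddb|F|^2$. For this metric $\delta$ is $1$-Lipschitz, and $r$ oscillates by at most $2$ on the ball of radius $\delta(x)$ about $x$. Let $\{\chi_j\}$ be a Whitney partition of unity subordinate to balls of radius $\delta(x_j)/4$ about points $x_j$. Then $\wt r=\sum r(x_j)\chi_j$ satisfies $\wt r\ge3$ and $|\wt r-r|\le2$, and its flat derivatives of order $k=1,2$ are bounded by $C\delta^{-k}$. By \eqref{radius},
\[
\ddb\log\wt r\ge-C_1\frac{L^{4n}}{\wt r\,|J|^4}\,\omega,\qquad \ddb\log(1+|F|^2)\ge L^{-4}\omega .
\]
Consider
\[
\Theta=\log\wt r+\log(1+|F|^2)+4\log|J| .
\]
It is PSH where $\wt r|J|^4>C_1L^{4n+4}$, and hence where $\Theta>(4n+6)\log L+\log C_1$. It tends to $-\infty$ along $\{J=0\}$. Therefore
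\[
\Psi=\max\bigl\{\Theta,\ (4n+6)\log L+\log C_1+1\bigr\}
\]
is PSH on all of $M$, with logarithmic growth.

The function $u=\Psi+\log(1+|F|^2)+\log|J|$ is strictly PSH on $M^0=\{u>-\infty\}$. By Proposition \ref{sup}, $u_1$ is strictly PSH on $M$. It has logarithmic growth. Since $u\ge\log\wt r+5\log|J|$, \eqref{small} gives
\[
u_1\ge\log(r/2)+5(\log|J|)_1\ge(1-o(1))\log r .
\]
We smooth $u_1$ by Richberg's theorem and add a constant. Grauert's theorem shows that $M$ is Stein.
\end{proof}

\section{Finite generation}\label{Sec4}

In Subsections \ref{moving}--\ref{loj} we assume Property (H).

\subsection{Moving holomorphic discs}\label{moving}

Embed $M$ as a closed submanifold of some $\C^N$. Let $\Delta_T=\{|\zeta|<T\}$. A \emph{disc of radius $T$} is a holomorphic map $c$ from a neighborhood of $\overline\Delta_T$ to $M$. A \emph{field along $c$} is a holomorphic section of $c^*TM$ near $\overline\Delta_T$. In the next two lemmas, $g$ may be replaced by any complete continuous semipositive metric. Part (2) of the first lemma is needed only in Section \ref{Sec5}.

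\begin{lemma}\label{linear}
Let $c$ be a disc of radius $T$, and let $v\in T_{c(0)}M$.
\begin{enumerate}[label=(\arabic*)]
\item There is a field $W$ along $c$ with $W(0)=v$ and $|W|\le2|v|$ on $\partial\Delta_T$.
\item Let $\epsilon>0$ and $m\in\mathbb N$. Suppose that $T\ge2$ and that $c(\overline\Delta_2)$ lies in a compact set $Q$. Then there is a field $W$ with $W(0)=v$ and $|W|\le CT^\epsilon|v|$ on $\partial\Delta_T$, whose Taylor coefficients $W_1,\dots,W_m\in\C^N$ are bounded by $C|v|$. Here $C=C(Q,m,\epsilon)$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1) take $m=\epsilon=0$. Give the space of fields the norm
\[
\max\Bigl\{T^{-\epsilon}\max_{\partial\Delta_T}|W|,\ |W_1|,\dots,|W_m|\Bigr\}.
\]
Let $\xi_0$ be a unit covector at $c(0)$, and let $\kappa$ be the norm of the functional $W\mapsto\xi_0(W(0))$. By duality it suffices to show that $\kappa\ge1$ in case (1), and $\kappa\ge1/C$ in case (2).

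By the Hahn--Banach theorem,
\[
\xi_0(W(0))=\int W\,d\mu+\sum_{j=1}^m b_j(W_j),\qquad T^\epsilon\|\mu\|+\sum|b_j|\le\kappa,
\]
where $\mu$ is a $c^*T^*M$-valued measure on $\partial\Delta_T$ and $b_j\in(\C^N)^*$. Let $b=\sum b_j\zeta^{-j}$, restricted to $c^*TM$. The measure $\mu+b\,d\theta/2\pi$ represents evaluation at $0$. By the theorem of F.~and M.~Riesz it equals $\xi\,d\theta/2\pi$, where $\xi$ is a holomorphic section of $c^*T^*M$ of Hardy class $H^1$ with $\xi(0)=\xi_0$.

Let $I(t)$ and $I_b(t)$ be the means of $|\xi|$ and $|\xi-b|$ over $|\zeta|=t$. Semipositivity shows that $I\ge1$ is nondecreasing, and that $\log I_b$ is convex in $\log t$. Also $I_b(T)=\|\mu\|\le\kappa T^{-\epsilon}$. This proves (1). In case (2), $|I-I_b|\le C\kappa$ on $[1,2]$. If $\kappa$ is small in terms of $Q,m,\epsilon$, then $I_b(1)\ge1/2$ and $I_b(2)\ge2^{-\epsilon}I_b(1)$. Convexity gives $I_b(T)\ge T^{-\epsilon}/2$. So $\kappa\ge1/2$, a contradiction.
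\end{proof}

\begin{lemma}\label{move}
Let $x,y\in M$.
\begin{enumerate}[label=(\arabic*)]
\item For every disc $c$ of radius $T$ with $c(0)=x$, there is a disc $c'$ of radius $T$ with $c'(0)=y$ and $d(c,c')\le4d(x,y)$ on $\partial\Delta_T$.
\item For every $T>1$, there is a disc $c$ of radius $T$ with $c(0)=x$, $c(1)=y$ and $d(x,c)\le4Td(x,y)$ on $\partial\Delta_T$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\Pi$ be a holomorphic retraction of a neighborhood of $M$ onto $M$. Choose an almost minimizing path from $x$ to $y$, and subdivide it finely. For (1) we move the center from one subdivision point to the next. We choose $v\in T_{c(0)}M$ such that $\Pi(c(0)+v)$ is the next point, take $W$ from Lemma \ref{linear}(1), and replace $c$ by $\Pi(c+W)$.

As long as the boundary has moved by at most $4d(x,y)$, it lies in a fixed compact set. The disc then lies in the holomorphic hull of this set, which is compact. On the hull, $g$ is comparable to the Euclidean metric. So $|W|_{\C^N}\le C|v|$ on all of $\overline\Delta_T$, by the maximum principle. For a sufficiently fine subdivision every step is therefore defined, and moves each boundary point by at most $(2+o(1))|v|$. Summing over the steps proves (1).

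For (2), we start from the constant disc at $x$ and move the point $c(1)$. After an automorphism of $\Delta_T$, Lemma \ref{linear}(1) gives $W$ with $W(1)=v$. We use the field $\zeta W$, which vanishes at $0$ and is bounded by $2T|v|$ on $\partial\Delta_T$.
\end{proof}

\subsection{Functions from $L^2$ estimates}

In the next lemma, $F\in A^n$ is any map with $J\not\equiv0$.

\begin{lemma}\label{division}
Let $h\in\cO(M)$ and $k,N\geq0$. Suppose that
\[
|h||J|^k\le Cr^N\qquad\text{or}\qquad\int_M|h|^2|J|^2r^{-N}dV_g<\infty .
\]
Then $h\in\cO_{N'}(M)$, where $N'$ depends only on $k,N,F$ and $M$.
\end{lemma}

\begin{proof}
Consider the first hypothesis. Fix $q\in M^0$. Given $x$, take a disc of radius $2$ with $c(0)=x$ and $c(1)=q$, as in Lemma \ref{move}(2). On its boundary $r\le Cr(x)$. So $v=D\log r(x)-\log|J|\circ c$ is nonnegative there, for a constant $D$ depending on $F$. The function $v$ is superharmonic, and the Poisson kernel at $\zeta=1$ is at least $1/3$. Hence the boundary mean of $v$ is at most $3v(1)$. Thus the mean of $\log|J|\circ c$ is at least $-2D\log r(x)-C$. The mean value inequality gives $\log|h(x)|\le(N+2kD)\log r(x)+C$.

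Under the second hypothesis, we apply the mean value inequality in the chart of radius $\delta(x)$. There $|J|^2dV_g$ is a constant multiple of Lebesgue measure. By \eqref{radius} we get $|h||J|^{2n}\le Cr^{N_1}$, with $N_1$ independent of $h$. This is the first hypothesis.
\end{proof}

\begin{lemma}\label{jets}
The ring $A$ separates points and contains local coordinates at every point.
\end{lemma}

\begin{proof}
Regard functions as $K_M^{-1}$-valued $n$-forms, and recall that $K_M^{-1}$ is semipositive. We apply H\"ormander's theorem on the Stein manifold $M$. As the weight we take $k\Phi$, with $k$ large, plus cut-off logarithmic poles at two given points. This produces holomorphic functions with prescribed $1$-jets at these points and with $\int|h|^2e^{-k\Phi}dV_g<\infty$. They lie in $A$ by Lemma \ref{division}.
\end{proof}

We use the following case of Ohsawa's extension theorem \cite{Ohs}. Let $E$ be a semipositive Hermitian line bundle on a Stein $n$-fold, and let $\varphi$ be PSH. Let $F$ be a holomorphic map to $\C^n$, and let $x$ be a point with $J(x)\neq0$ and $\varphi(x)>-\infty$. Then for each $e\in E_x$ there is a holomorphic $E$-valued $n$-form $\Omega$ such that $\Omega(x)=e\otimes J(x)$ and
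\begin{equation}\label{OT}
\int|\Omega|^2e^{-\varphi}\bigl(1+|F-F(x)|^2\bigr)^{-n-1}\le C_n|e|^2e^{-\varphi(x)} .
\end{equation}

Call a nonzero $f\in A$ \emph{good} if it has the following two properties.
\begin{enumerate}[label=(\roman*)]
\item For some $F\in A^n$ with $J\not\equiv0$, the section $f/J$ of $K_M^{-1}$ is holomorphic.
\item For every $k$ there is a finite tuple $G$ of elements of $A$ with $r^k|f|\le|G|$.
\end{enumerate}

\begin{proposition}\label{good}
For every $q\in M$ there is a good function with $f(q)=1$.
\end{proposition}

\begin{proof}
By Lemma \ref{jets}, choose $F\in A^n$ with $J(q)\ne0$. Apply \eqref{OT} at $q$ with $E=K_M^{-1}$ and $\varphi=\log|J|^2$. We get $f\in\cO(M)$ with $f(q)=1$ and $\int|f|^2|J|^{-2}r^{-N}dV_g<\infty$. Then $f/J$ is locally square integrable, hence holomorphic. Also $f\in A$ by Lemma \ref{division}.

Next apply \eqref{OT} at an arbitrary $x\in M^0$, with $E$ trivial and $\varphi=k\Phi$. Since $1+|F-F(x)|^2\le2(1+|F|^2)(1+|F(x)|^2)$, we get an $n$-form $\Omega_x$ with $\Omega_x(x)=J(x)$ and
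\[
\|\Omega_x\|^2:=\int|\Omega_x|^2r^{-N_k}\le Cr(x)^{N_0-k/2}.
\]
Here $N_k$ and $C$ do not depend on $x$, and $N_0$ depends on neither $x$ nor $k$. Let $\mathcal H$ be the Hilbert space of holomorphic $n$-forms for this norm. By Lemma \ref{division}, the injective map $\Omega\mapsto f\Omega/J$ sends $\mathcal H$ into a fixed space $\cO_d(M)$. So $\mathcal H$ has finite dimension. Let $G$ be the image of an orthonormal basis. The Cauchy--Schwarz inequality gives
\[
|f(x)|=|f\Omega_x/J|(x)\le\|\Omega_x\|\,|G(x)|\le Cr(x)^{N_0/2-k/4}|G(x)| .
\]
This extends to $M$ by continuity. As $k$ is arbitrary, (ii) follows.
\end{proof}

\begin{lemma}\label{alg}
Let $0\ne f\in A$, $A_f=A[1/f]$ and $U=\{f\ne0\}$. Suppose that a finite tuple of elements of $A_f$ defines a proper map on $U$. Then $A_f$ is finitely generated, and $U\to\Spec A_f$ is biholomorphic. This applies in particular when $f$ is good.
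\end{lemma}

\begin{proof}
An element of $K$ which is integral over $A$ is holomorphic and has polynomial growth. So $A$ and $A_f$ are normal. By Lemma \ref{field}, there is a finitely generated normal subalgebra $B\subset A_f$ which contains the given tuple and has fraction field $K$. The map $U\to Y=\Spec B$ is proper. Its fibers are finite because $U$ is Stein. It is onto because $Y$ is irreducible of dimension $n$.

The space $A$ has a countable basis, and each basis element is a rational function on $Y$. Outside countably many hypersurfaces of $Y$, all elements of $A$ are therefore constant on each fiber. By Lemma \ref{jets} these fibers are single points. A finite map of degree one onto a normal space is biholomorphic. Each element of $A_f$ is now a rational function on $Y$ without poles, so $A_f=B$.

If $f$ is good, the tuple $(G,1/f)$ from (ii), with $k=1$, is proper on $U$.
\end{proof}

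\subsection{A {\L}ojasiewicz inequality}\label{loj}

At this point $M$ is covered by affine open sets. We must still show that finitely many of them suffice, and that their defining functions are not simultaneously too small at infinity.

\begin{proposition}\label{Loj}
There are good functions $f^{(1)},\dots,f^{(j)}$ with $\sum_{i\le j}|f^{(i)}|\ge r^{-j}$.
\end{proposition}

\begin{proof}
Choose good functions $f^{(1)},f^{(2)},\dots$ without common zeros, such that $f=f^{(1)}$ satisfies $f(p)=1$. If the assertion fails, there are points $x_j$ with
\begin{equation}\label{tiny}
\sum_{i\le j}|f^{(i)}(x_j)|<R_j^{-j},\qquad R_j=r(x_j).
\end{equation}
A limit point of $(x_j)$ would be a common zero, so $R_j\to\infty$. We shall produce a common zero nevertheless.

\smallskip\noindent\textbf{Step 1: A formal arc.}
Apply Lemma \ref{move}(2) with $T=R_j$, and rescale. We get discs $c_j$ of radius $1$ with $c_j(0)=x_j$, $c_j(1/R_j)=p$, and $r\le5R_j^2$ on the boundary. For $h\in\cO_d(M)$, all Taylor coefficients of $h\circ c_j$ are bounded by $CR_j^{2d}$. Choose an integer $m$ with $f\in\cO_{m/2}(M)$, and write $f\circ c_j=\sum a_{jk}t^k$. Then
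\[
1=f(p)=\sum_{k\le m}a_{jk}R_j^{-k}+O(R_j^{-1}).
\]
After passing to a subsequence, there is a fixed $k\le m$ with $|a_{jk}|\ge c>0$ for all $j$.

Let $\mathcal R$ be the ring of sequences which are $O(R_j^N)$ for some $N$. Let $\mathfrak n$ be the ideal of those which are $O(R_j^{-N})$ for every $N$. Taylor expansion along the $c_j$ defines a homomorphism $A\to(\mathcal R/\mathfrak n)[[t]]$. The coefficients of its values, together with the inverse of $(a_{jk})_j$, generate a nonzero $\C$-algebra of countable dimension. The quotient of this algebra by a maximal ideal is a field of countable dimension over $\C$, so it equals $\C$. Using \eqref{tiny}, we obtain a $\C$-algebra homomorphism $\gamma:A\to\C[[t]]$ such that
\begin{equation}\label{arc}
\gamma(f)\not\equiv0\pmod{t^{m+1}},\qquad \gamma(f^{(i)})(0)=0\quad\text{for all }i .
\end{equation}

\smallskip\noindent\textbf{Step 2: A convergent arc.}
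Let $F=(f_1,\dots,f_n)$ be attached to $f$ as in (i), and let $\partial_i=\partial/\partial f_i$ on $M^0$. For $h\in A$, the function
\[
f\,\partial_ih=(f/J)\,df_1\wedge\dots\wedge df_{i-1}\wedge dh\wedge df_{i+1}\wedge\dots\wedge df_n
\]
is holomorphic on $M$, and $|f\partial_ih||J|$ has polynomial growth. By Lemma \ref{division}, $f\partial_iA\subset A$. By induction, $\partial^\alpha A\subset f^{-2|\alpha|}A$. Extend $\gamma$ to a homomorphism $A_f\to\C((t))$. For $\varepsilon\in(t^{3m+1}\C[[t]])^n$, put
\[
\gamma_\varepsilon(h)=\sum_\alpha\gamma(\partial^\alpha h)\frac{\varepsilon^\alpha}{\alpha!},\qquad h\in A .
\]
The term of index $\alpha$ has order at least $(m+1)|\alpha|$. So $\gamma_\varepsilon$ is a homomorphism $A\to\C[[t]]$ which agrees with $\gamma$ modulo $t^{m+1}$. It still satisfies \eqref{arc}, and $\gamma_\varepsilon(F)=\gamma(F)+\varepsilon$.

By Lemma \ref{alg}, $A_f$ is generated by $1/f$ and finitely many elements of $A$. Each of these satisfies a polynomial equation over $\C[F]$. Choose $\varepsilon$ such that $\gamma_\varepsilon(F)$ is a polynomial of degree at most $3m+1$, with a general coefficient of $t^{3m+1}$. Then the leading coefficients of these equations do not vanish identically along $\gamma_\varepsilon(F)$. The images of the generators are algebraic series, so they converge. By Lemma \ref{alg} again, $\gamma_\varepsilon$ is induced by a holomorphic map $c$ from a small punctured disc to $\{f\ne0\}\subset M$.

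\smallskip\noindent\textbf{Step 3: The arc has a limit point.}
Every element of $A$ is bounded along $c$ near $t=0$, and $|f\circ c|\ge C^{-1}|t|^m$ there. Property (ii) gives $(r\circ c)^k\le C_k|t|^{-m}$ for every $k$. Hence the subharmonic function $\Phi\circ c$ is $o(\log(1/|t|))$, and so it is bounded above near $0$. Since $\Phi$ is an exhaustion, $c(t)$ has a limit point $x\in M$ as $t\to0$. Then $h(x)=\gamma(h)(0)$ for all $h\in A$. By \eqref{arc}, $x$ is a common zero of the $f^{(i)}$. This is a contradiction.
\end{proof}

\subsection{Proofs of Theorem \ref{main} and Corollary \ref{surface}}

The following rescaling lemma is our form of bend and break.

\begin{lemma}\label{break}
Let $M\subset\C^N$ be closed, with coordinates $h_1,\dots,h_N$, and let $m_i>0$. Let $c_j$ be discs of radii $T_j\to\infty$, with $c_j(0)\to x$ and $|h_i\circ c_j|\le CT_j^{m_i}$. Then at least one of the following holds.
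\begin{enumerate}[label=(\arabic*)]
\item A subsequence converges locally uniformly to a polynomial map $c:\C\to M$ with $\deg(h_i\circ c)\le m_i$ for all $i$.
\item There is a nonconstant polynomial map $c:\C\to M$ with $c(0)=x$ and $\deg(h_i\circ c)<m_i$ for all $i$.
\end{enumerate}
\end{lemma}

\begin{proof}
The Taylor coefficients of $h_i\circ c_j$ satisfy $|a^j_{ik}|\le CT_j^{m_i-k}$. So the terms with $k>m_i$ sum to a function which tends to zero locally uniformly, and a coefficient with $k=m_i$ stays bounded. Put
\[
\lambda_j=\max\bigl(\{1\}\cup\{|a^j_{ik}|^{1/k}:1\le k<m_i\}\bigr).
\]
If $\lambda_j$ has a bounded subsequence, then (1) holds. Otherwise a subsequence of $c_j(\zeta/\lambda_j)$ converges to a map as in (2).
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Proposition \ref{Loj} and property (ii) with $k=j+1$, there is a finite tuple $G$ in $A$ with $|G|\ge r$. It is proper. Lemma \ref{alg}, with $f=1$, shows that $A$ is finitely generated and that $M\cong\Spec A$.

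The universal cover of $M$ also has Property (H). So it is affine, and the covering map is a morphism of varieties. A morphism with discrete fibers has finite fibers. Hence $\pi_1(M)$ is finite.

Finally, let $h_i\in\cO_{m_i}(M)$ generate $A$, and let $x\ne y$. Lemma \ref{move}(2) gives discs of arbitrarily large radius $T$ with $c(0)=x$, $c(1)=y$ and $|h_i\circ c|\le CT^{m_i}$. In either case of Lemma \ref{break}, we get a nonconstant polynomial curve through $x$ with $\deg(h_i\circ c)\le m_i$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{surface}]
We may assume that $M$ is noncompact. Let $k$ be as in Lemma \ref{field}. If $k=0$ then $A=\C$, and if $k=n$ we apply Theorem \ref{main}. It remains to treat $k=1$, which we do in any dimension.

We claim that $\deg(fh)=\deg f+\deg h$ for nonzero $f,h\in A$. For large $t$, let $|f|$ attain its maximum over $\overline B(p,t)$ at $x$. By \eqref{three} and the gradient bound preceding \eqref{grad}, we have $|df|\le C|f(x)|/t$ on $B(x,t)$. So $|f|\ge|f(x)|/2$ on $\overline B(x,ct)$. By \eqref{three}, the maximum of $|h|$ on this ball is at least $c'\max_{\overline B(p,t)}|h|$. This gives $\deg(fh)\ge\deg f+\deg h$, and the reverse inequality is clear.

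Thus $-\deg$ is a nontrivial valuation on $K$, which is the function field of a curve. It is therefore discrete, with residue field $\C$. Up to a factor, the degrees of the elements of $A$ form a subsemigroup of $\mathbb N$. Such a semigroup is finitely generated. Choose an element of $A$ for each generator. These elements generate $A$, by induction on the degree.
\end{proof}

\section{Uniformization}\label{Sec5}

In this section we prove Theorem \ref{unif}, by induction on $n$. We discard the constant $h_i$, so that $e_i\ge1$. By Theorem \ref{main} we may add finitely many functions and assume that the $h_i\in\cO_{e_i}(M)$ generate $A$. They embed $M$ in $\C^N$. Put
\[
\rho=\max\{1,|h_1|^{1/e_1},\dots,|h_N|^{1/e_N}\}.
\]
Then $\rho\asymp r$, and $\rho$ is Lipschitz by \eqref{grad}.

\subsection{Curves of minimal slope}

The \emph{slope} of a nonconstant polynomial curve $c:\C\to M$ is $\max_i\deg(h_i\circ c)/e_i$. The slopes lie in a discrete set, and the proof of Theorem \ref{main} gives a curve of slope at most $1$. Let $\ell\in(0,1]$ be the minimal slope. Case (2) of Lemma \ref{break} cannot occur for $m_i=\ell e_i$. We deduce the following fact.

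\smallskip
\noindent$(*)$ \emph{Consider discs of radii $T\ge2$, with centers in a fixed compact set and with $\rho\circ c\le C_0T^\ell$. They are uniformly bounded on $\overline\Delta_2$. Every sequence of them with $T\to\infty$ has a subsequence converging to a polynomial map with $\deg(h_i\circ c)\le\ell e_i$.}
\smallskip

Fix a curve $c_0$ of slope $\ell$. Let $P$ be the set of polynomial maps $c:\C\to M$,
\[
h_i\circ c=\sum_{k\le\ell e_i}a_{ik}\zeta^k,
\]
whose coefficient $a_{ik}$ agrees with that of $c_0$ whenever $k=\ell e_i$. This is an affine variety, and it consists of nonconstant curves. Let $\pi:P\to M$ be the map $c\mapsto c(0)$.

\begin{lemma}\label{parallel}
\begin{enumerate}[label=(\arabic*)]
\item For $c\in P$ we have $|a_{ik}|\le C\rho(c(0))^{e_i-k/\ell}$. In particular, $\pi$ is finite, and $\rho(c(\zeta))\le C(\rho(c(0))+|\zeta|^\ell)$.
\item Let $Q\subset M$ be compact. If $c\in P$, $c(0)=x\in Q$ and $d(x,y)\le1$, then there is $c'\in P$ with $c'(0)=y$ whose coefficients differ from those of $c$ by at most $C_Q\,d(x,y)$.
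\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $T=\max|a_{ik}|^{1/(\ell e_i-k)}$, taken over $0\le k<\ell e_i$, and let $R=r(c(0))$. We must show that $T^\ell\le CR$, and we may assume $T\ge2$. On $\overline\Delta_T$ we have $\rho\circ c\le CT^\ell$. By Lemma \ref{move}(1), move the center of $c|_{\overline\Delta_T}$ to $p$, and call the new disc $c'$. By \eqref{grad},
\[
|h_i\circ c'-h_i\circ c|\le CR\,T^{\ell e_i-\ell}\qquad\text{on }\overline\Delta_T .
\]
By $(*)$, the Taylor coefficients of $c'$ are bounded. For a pair $(i,k)$ which realizes $T$, Cauchy's estimate gives
\[
T^{\ell e_i-k}\le C+CR\,T^{\ell e_i-k-\ell}.
\]
Hence $T\le C$ or $T^\ell\le CR$.

(2) Let $s=d(x,y)$, and let $T$ be large. We repeat the proof of Lemma \ref{move}(1) for $c|_{\overline\Delta_T}$, now with the fields of Lemma \ref{linear}(2). We take $\epsilon=\ell/2$ and $m\ge\max\ell e_i$. As long as the boundary has moved by at most $T^\ell$, the discs map $\overline\Delta_2$ into a fixed compact set, by $(*)$. So the constant in Lemma \ref{linear}(2) is independent of $T$. The total displacement of the boundary is then at most $CsT^{\ell/2}<T^\ell$, and the process reaches a disc $c_T$ centered at $y$.

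The $m$-jet of $\Pi(c+W)$ at $0$ is a holomorphic function of the $m$-jets of $c$ and $W$. So each step changes the $m$-jet by $O(|v|)$, and the total change is at most $Cs$. Moreover, $|h_i\circ c_T-h_i\circ c|\le CT^{\ell e_i-\ell/2}$ on $\overline\Delta_T$. By $(*)$ and Cauchy's estimate, a subsequence of $c_T$ converges to the required $c'\in P$.
\end{proof}

By (2), every irreducible component of $P$ dominates $M$. Fix one, and call it $P_1$. The translations $c(\zeta)\mapsto c(\zeta+t)$ preserve $P_1$. Their generator is a nonzero derivation $X$ of $\C(P_1)$ with $X^kh_i=k!\,a_{ik}$.

Let $\wt M$ be the normalization of $M$ in the Galois closure of $\C(P_1)/K$. Let $\Gamma$ be the Galois group and $\wt A$ the coordinate ring of $\wt M$. Put
\[
\wt A_e=\{h\in\wt A:\ |h|\le C\rho^e\}.
\]
Then $\wt A_0=\C$, and $\wt A_e=0$ for $e<0$. The derivation $X$ extends uniquely to $\C(\wt M)$, and it has conjugates $X^\sigma=\sigma X\sigma^{-1}$ for $\sigma\in\Gamma$. We think of these as the branches of a multivalued vector field on $M$. Lemma \ref{parallel} gives two facts.
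\begin{enumerate}[label=(\alph*)]
\item $X^\sigma h_i\in\wt A_{e_i-1/\ell}$.
\item The first derivatives of $X^\sigma h_i$ with respect to local coordinates \emph{of $M$} are locally bounded on $\wt M$.
\end{enumerate}

\subsection{The vector field has no branching}

\begin{lemma}\label{lower}
If $h\in\wt A_e$ and $X^\sigma h\in\wt A$, then $X^\sigma h\in\wt A_{e-1/\ell}$.
\end{lemma}

\begin{proof}
We may assume $e\ge0$. Choose $0\ne b\in A$ such that $\wt M\to M$ is unramified over $\{b\ne0\}$. Let $\wt x$ lie over a point $x$ with $b(x)\ne0$. The integral curve of $X^\sigma$ through $\wt x$ lies over a curve $c\in P$ with $c(0)=x$. It continues to a finite branched cover of $\C$, on which $dh/d\zeta=X^\sigma h$.

The polynomial $b\circ c$ has degree bounded independently of $x$. So there is $t\asymp\rho(x)^{1/\ell}$ such that $b\circ c$ has no zeros in $t/2\le|\zeta|\le2t$. Over this annulus $|h|\le C\rho(x)^e$, by Lemma \ref{parallel}(1). Cauchy's estimate gives $|X^\sigma h|\le C\rho(x)^e/t$ over $|\zeta|=t$. By the maximum principle the same bound holds at $\wt x$.
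\end{proof}

\begin{lemma}\label{commute}
The derivations $X^\sigma$ commute with each other.
\end{lemma}

\begin{proof}
Suppose that $Y=[X^\sigma,X^{\sigma'}]\ne0$. By (a) and (b), the functions $X^\sigma X^{\sigma'}h_i$ are locally bounded, so they lie in $\wt A$. By Lemma \ref{lower}, $Yh_i\in\wt A_{e_i-2/\ell}$. For $0<\eta\le1$, the dual norm
\[
|\xi|_\eta^2=\sum_{\gamma\in\Gamma}|\xi(Y^\gamma)|^2+\eta^2|\xi|^2
\]
defines a continuous semipositive metric on $M$. We have $|d\rho|_\eta\le C\rho^{1-2/\ell}+C\eta$, so this metric is complete.

Fix two distinct points $x,y$ on a local integral curve of a branch of $Y$. Their distance is bounded independently of $\eta$. Given a large $T$, choose $\eta$ so small that $|d(\rho^{2/\ell})|_\eta\le C$ on $\{\rho\le T\}$, with $C$ independent of $T$. Lemma \ref{move}(2) gives a disc of radius $T$ with $c(0)=x$, $c(1)=y$ and $\rho\circ c\le CT^{\ell/2}$. By Lemma \ref{break}, there is a nonconstant polynomial curve of slope at most $\ell/2$. This contradicts the minimality of $\ell$.
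\end{proof}

\begin{proposition}\label{slice}
The map $\wt M\to M$ is unramified, and $X$ is a derivation of $\wt A$ with $X\wt A_e\subset\wt A_{e-1/\ell}$ for all $e$. There is $z\in\wt A_{1/\ell}$ with $Xz=1$.
\end{proposition}

\begin{proof}
\textbf{Step 1: Each $X^\sigma$ preserves $\wt A$.}
Since $\wt M$ is normal, it suffices to work at a general point of a ramification divisor. There we have coordinates $(x_1,x')$ on $M$ and $(\tau,x')$ on $\wt M$, with $x_1=\tau^\nu$ and $\nu\ge2$. Let $\gamma\ne1$ generate the inertia group. The functions $(X^\sigma)^kh_i$ generate $\C(\wt M)$, so $\gamma$ does not commute with all the $X^\sigma$. Hence $Y=X^{\gamma\sigma}-X^\sigma\ne0$ for some $\sigma$.

By (b), every conjugate $X'$ of $X$ satisfies $X'x_j=b_j(x')+O(\tau^\nu)$. The functions $b_j$ are the same for $X^\sigma$ and $X^{\gamma\sigma}$. So
\[
Yx_j=\tau^k\bigl(y_j(x')+O(\tau)\bigr),\qquad k\ge\nu,
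\]
where some $y_j$ is not identically zero. By (b) and Lemma \ref{commute},
\[
0=[X',Y]x_j=\frac k\nu\,b_1y_j\,\tau^{k-\nu}+O(\tau^{k-\nu+1}).
\]
Thus $b_1=0$, and $X'\tau=X'x_1/(\nu\tau^{\nu-1})=O(\tau)$. So $X'$ is a regular vector field on $\wt M$ at this point. We also see that the vector field $Y$ vanishes along $\{\tau=0\}$.

\smallskip\noindent\textbf{Step 2: Linear combinations have no zeros.}
Let $Y$ be any nonzero linear combination of the $X^\sigma$. By Step 1 and Lemma \ref{lower}, $Y\wt A_e\subset\wt A_{e-1/\ell}$. So $Y$ is locally nilpotent. Its orbits project to polynomial curves in $M$, given by
\[
h_i\circ c=\sum_{k\le\ell e_i}(Y^kh_i)\,\frac{\zeta^k}{k!}.
\]
The general one is nonconstant, so its slope is exactly $\ell$. Hence $Y^kh_i\ne0$ for some $i$ with $k=\ell e_i$. This function lies in $\wt A_0=\C$. Then $z=Y^{k-1}h_i/Y^kh_i$ lies in $\wt A_{1/\ell}$ and satisfies $Yz=1$.

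In particular $Y$ has no zeros. By the last sentence of Step 1, there is no ramification divisor. Purity of the branch locus shows that $\wt M\to M$ is unramified. Taking $Y=X$ gives the other assertions.
\end{proof}

\subsection{Proof of Theorem \ref{unif}}

Give the finite cover $\wt M$ the pulled-back metric. Its distance function is comparable to $\rho$, so $\wt A_e=\cO_e(\wt M)$. Let $M'=\{z=0\}$. The flow of $X$ identifies $\wt M$ with $M'\times\C$, where $z$ is the coordinate on $\C$. Let $\varpi:\wt M\to M'$ be the projection. We have
\[
h_i=\sum_kh_i^{(k)}z^k,\qquad h_i^{(k)}=\frac1{k!}\sum_j\frac{(-z)^j}{j!}X^{k+j}h_i\in\wt A_{e_i-k/\ell},
\]
and the $h_i^{(k)}$ are functions on $M'$. Put $\rho'=\rho|_{M'}=\max\{1,|h_i^{(0)}|^{1/e_i}\}$. These formulas and $z\in\wt A_{1/\ell}$ give
\begin{equation}\label{split}
\rho(y,z)\asymp\rho'(y)+|z|^\ell .
\end{equation}

Suppose that $n>1$. We construct a metric $g'$ on $M'$ which satisfies the hypotheses of the theorem. A regularized maximum gives a smooth PSH function $\psi$ on $M'$ with $|\psi-\log\rho'|\le1$. For a large constant $\Lambda$, define the dual norm of $g'$ by
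\[
|\xi|_{g'}^2=\frac1{2\pi}\int_0^{2\pi}|\varpi^*\xi|^2\bigl(y,\Lambda e^{\psi(y)/\ell+\sqrt{-1}\theta}\bigr)\,d\theta,\qquad \xi\in T_y^*M'.
\]
The mean of a PSH function over circles in $z$ is PSH in the other variables together with the logarithm of the radius, and it increases with the radius. So $|\xi|_{g'}^2$ is PSH on $T^*M'$. That is, $g'$ has $BI\ge0$.

By \eqref{grad} and \eqref{split}, $|dh_i^{(0)}|_{g'}\le C\rho'^{\,e_i-1}$. Thus the proper function $\rho'$ is Lipschitz for $g'$. So $g'$ is complete and $\rho'\le Cr'$, where $r'$ is defined by $g'$ and a point $p'\in M'$.

For the reverse inequality, consider the region $|z|\le\frac12\Lambda e^{\psi/\ell}$. There the Poisson formula gives $|\varpi^*\xi|^2\le3|\xi|^2_{g'}$. So $\varpi$ increases lengths by a factor of at most $\sqrt3$ in this region. Let $R=\rho'(y)$ be large. A minimizing geodesic from $(y,0)$ to $(p',0)$ has length at most $C_1R$, and $|z|^\ell\le C_1R$ along it. The constant $C_1$ does not depend on $\Lambda$. If $\Lambda$ is large, the geodesic stays in the region as long as $\rho'\circ\varpi\ge R/2$. Hence $y$ is within $g'$-distance $\sqrt3C_1R$ of a point where $\rho'=R/2$. Iterating and summing, we get $r'\le C\rho'$.

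So $(M',g')$ satisfies \eqref{ballbox}. It has Property (H), because the $h_i^{(0)}$ immerse $M'$. By induction, $M'$ has global coordinates $z_1,\dots,z_{n-1}$ with $\rho'\asymp1+\sum_{j<n}|z_j|^{1/w_j}$. When $n=1$, $M'$ is a point and this is trivially true. Put $z_n=z$ and $w_n=1/\ell$. By \eqref{split}, $\wt M\cong\C^n$ and $\rho\asymp1+\sum|z_j|^{1/w_j}$.

The affine variety $M$ has the homotopy type of a finite complex, and $1=\chi(\wt M)=|\Gamma|\,\chi(M)$. Therefore $\wt M=M$. The description of $\cO_d(M)$ follows from Cauchy's estimates on the polydiscs $\{|z_j|\le t^{w_j}\}$. \qed

\section{Examples}\label{Sec6}

If $g$ has $BI\ge0$ and $u$ is a smooth PSH function, then $e^{-2u}g$ also has $BI\ge0$. The curvature is positive when $u$ is strictly PSH. This gives many metrics which are neither K\"ahler nor Chern-flat.

\begin{example}\label{conf}
Let $g$ be a left-invariant metric on a simply connected nilpotent complex Lie group. By \eqref{ballbox}, there is a smooth PSH function $\psi$ with $\psi-\log r$ bounded. For $0<\theta<1$, the metric $e^{-2\theta\psi}g$ is complete, and its distance function is comparable to $r^{1-\theta}$. So it satisfies the hypotheses of Theorem \ref{unif}.

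On the other hand, let $g_0$ be the Euclidean metric on $\C^n$. Let $u$ be a smooth radial PSH function which equals $\frac12\log|z|-\log\log|z|$ for large $|z|$. For $e^{-2u}g_0$ we have $r\asymp|z|^{1/2}\log|z|$ at infinity. Property (H) holds, but \eqref{ballbox} does not.
\end{example}

\begin{example}\label{wild}
On $\C^2$, choose $0<\delta_j\le2^{-j}$ and put
\[
u=\sum_{j\ge1}2^{-j-3}\log\bigl(\delta_j^2+|1-2^{-j}z_1|^2\bigr).
\]
This function is smooth and PSH, and $u\le\frac14\log(2+|z_1|)$. So $g=e^{-2u}g_0$ is complete, with $BI\ge0$ and Property (H). The norm of its torsion is a constant multiple of $e^u|du|_{g_0}$. Fix $\delta_1,\dots,\delta_{j-1}$ and let $\delta_j\to0$. At the point $(2^j(1+\delta_j),0)$ the torsion tends to infinity, while the distance to the origin stays bounded. Both statements are uniform in the later $\delta_i$. Choosing the $\delta_j$ inductively, we can make the torsion exceed any prescribed function of $r$ along a divergent sequence.
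\end{example}

\begin{example}
Property (H) cannot be dropped from the embedding statement of Theorem \ref{main}. For $n\ge2$, the Hopf metric $|z|^{-2}g_0$ on $\C^n\setminus\{0\}$ is complete and has $BI\ge0$, and this manifold is not Stein. Simply connected Chern-flat examples which are not Stein are constructed in \cite{LWY}.
\end{example}

\end{document}
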